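\documentclass[twocolumn,amsmath,amssymb,aps,nofootinbib]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{A solution to the metric Kadec--Pe{\l}czy\'nski problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Any two Banach spaces that are not isomorphic to Hilbert spaces contain
bi-Lipschitz copies of a common compact doubling space that does not embed
into Hilbert space. We prove a general form of this statement for all
superreflexive targets, and we determine which sets of exponents can occur as
$\{p>1 : M \text{ embeds into } L_p\}$.
\end{abstract}

\maketitle

Given a metric space $M$ and a real Banach space $X$, write $c_X(M)$ for the
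infimum of those $D\ge1$ for which some $f:M\to X$ satisfies
\begin{equation}
d(x,y)\le |f(x)-f(y)|\le D\,d(x,y)
\label{eq:bilip}
\end{equation}
on all pairs of points. We say that $M$ \emph{embeds} into $X$ when
$c_X(M)<\infty$. For a finite-dimensional normed space $E$, the same infimum
taken over linear maps is written $\lambda_X(E)$. A metric space is
\emph{doubling} if each ball is covered by a bounded number of balls of half
its radius.

A Banach space is \emph{uniformly convex} if two points of its unit ball must
be uniformly close when their midpoint has norm close to $1$, and
\emph{superreflexive} if this holds for an equivalent norm. Finally, $X$ is
\emph{crudely finitely representable} in $Z$ if $\lambda_Z$ is bounded on the
finite-dimensional subspaces of $X$. In that case, whenever $M$ embeds into
$X$, its finite subsets embed into $Z$ with bounded distortion.

We show that for a superreflexive target nothing more can be deduced, even
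from embeddings into many spaces at once.

\begin{theo}\label{theo:main}
Let $X_1,X_2,\dots$ be infinite-dimensional Banach spaces and let
$Z_1,Z_2,\dots$ be superreflexive spaces, repetitions being allowed. Assume
that no $X_i$ is crudely finitely representable in any $Z_j$. Then there is a
compact doubling metric space that embeds into every $X_i$ and into none of
the $Z_j$.
\end{theo}

For the spaces $L_p=L_p[0,1]$, all exponents can be prescribed together.

\begin{theo}\label{theo:spectrum}
A set $S\subset(1,\infty)$ equals
\[\{p\in(1,\infty) : M\text{ embeds into }L_p\}\]
for some separable metric space $M$ if and only if
\begin{itemize}
\item[(i)] $S$ is a countable union of compact sets;
\item[(ii)] $2\in S$ implies $S=(1,\infty)$;
\item[(iii)] $p\in S$ and $1<q<p<2$ imply $q\in S$.
\end{itemize}
The space $M$ can then be chosen compact and doubling, and such that it embeds
into $\ell_p$ for all $p\in S$.
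\end{theo}

For instance, some metric space embeds into $L_p$ exactly when $p\neq2$, and
another one exactly when $p$ is a rational number larger than $2$ (always
for $1<p<\infty$).

Linear subspaces behave very differently. By Kwapie\'n's theorem
\cite{Kwapien}, a common subspace of a space of type $2$ and a space of cotype
$2$ is isomorphic to a Hilbert space. It follows from the work of Kadec and
Pe{\l}czy\'nski \cite{KP} that, for $1\le p<q<r<\infty$, a common subspace of
$L_p$ and $L_r$ is isomorphic to a subspace of $L_q$. The \emph{metric
Kadec--Pe{\l}czy\'nski problem}, which belongs to the Ribe program started by
Bourgain's theorem on trees \cite{Bourgain}, asks whether this remains true
for metric spaces. It trivially does if $p=2$ or $r\le2$. Naor and Young
\cite{NY} gave a negative answer for $p=1$, $r>2$ and $q<\min(r,4)$. Their
obstruction is the modulus of convexity of $L_q$, so it applies just as well
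to $L_p$ when $1<p<q$. To our knowledge, no nontrivial case with $p>1$ was
settled. Theorem~\ref{theo:main} gives a negative answer in every nontrivial
case.

It also rules out any metric form of Kwapie\'n's theorem, including one based
on $2$-uniform convexity and smoothness. Take countably many properties of
metric spaces that are inherited through embeddings, each of which holds in
some Banach space not isomorphic to a Hilbert space. Then their conjunction
does not imply embeddability into Hilbert space, even for compact doubling
spaces.

The proof rests on the principle behind the self-improvement arguments of
Johnson and Schechtman \cite{JS} and Kloeckner \cite{Kloeckner}: a map into a
uniformly convex space is nearly affine where its stretch is nearly maximal.
Two further ideas come from OpenAI's solution of the Lang--Plaut problem
\cite{OpenAI}, which concerns finite-dimensional targets. These are the use of
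displaced sheets over periodic strips at widely separated scales, and the
lexicographic choice of an extremal derivative. What we add is a
three-dimensional arrangement that reveals only a prescribed set of distances,
and a way to encode a choice between several normed spaces in such partial
data. The latter is linearized as in Heinrich and Mankiewicz \cite{HM}.

We use two standard facts, for which see \cite{BL}. A Lipschitz map from an
open subset of $\R^n$ to a reflexive space is differentiable almost
everywhere, and along segments it is the integral of its derivative. An
ultrapower of a uniformly convex space $Z$ is uniformly convex, hence
reflexive, and has the same function $\lambda_Z$.

\begin{proof}[Proof of Theorem \ref{theo:main}]
A \emph{framework} $G$ is a nonempty finite metric space $(V,\rho)$ together
with a set of pairs of distinct points, called edges. We define $c_X(G)$ like
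the distortion, but ask for \eqref{eq:bilip} on the edges only. For a family
$\G$ of frameworks, put $c_X(\G)=\sup_{G\in\G}c_X(G)$.

The first lemma provides frameworks that can be realized in any one of several
given spaces.

\begin{lemm}\label{lemm:or}
Let $E_1,\dots,E_m$ be nonzero finite-dimensional normed spaces. There is a
countable family $\G$ of frameworks such that
\[c_X(\G)\le 2\min_i\lambda_X(E_i),\qquad
  \frac1{c_Z(\G)}\le\sum_{i=1}^m\frac1{\lambda_Z(E_i)}\]
for every Banach space $X$ and every uniformly convex space $Z$.
\end{lemm}

These realizations may disagree completely on the pairs that are not edges.
The second lemma, which is the main step, hides such pairs.

\begin{lemm}\label{lemm:hide}
There is a universal constant $C_0$ with the following property. For every
nonempty countable family $\G$ of frameworks, there is a compact doubling
space $M$ such that
\[c_X(M)\le C_0\,c_X(\G),\qquad c_Z(M)\ge c_Z(\G)\]
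for every infinite-dimensional Banach space $X$ and every uniformly convex
space $Z$.
\end{lemm}

Both proofs are postponed to the end of the paper.

Renorm the $Z_j$ to be uniformly convex. For $i\le m$, choose a nonzero
finite-dimensional subspace $E_{m,i}\subset X_i$ such that
$\lambda_{Z_j}(E_{m,i})\ge m^2$ for all $j\le m$: the hypothesis provides a
subspace for each $j$, and we take their sum. Let $\G_m$ be the family that
Lemma~\ref{lemm:or} associates with $E_{m,1},\dots,E_{m,m}$, and let
$\G=\bigcup_m\G_m$.

The number $c_{X_i}(\G_m)$ is finite for all $m$, because $X_i$ is
infinite-dimensional, and it is at most $2$ for $m\ge i$. On the other hand,
$c_{Z_j}(\G_m)\ge m$ for $m\ge j$. Hence $c_{X_i}(\G)<\infty$ and
$c_{Z_j}(\G)=\infty$ for all $i,j$, and Lemma~\ref{lemm:hide} gives the
required space.
\end{proof}

\begin{rema}
If there are only $k$ spaces $X_i$, we can keep just the families $\G_m$ with
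$m\ge k$, and then $c_{X_i}(M)\le2C_0$ for all $i$. Replacing each $Z_j$ by an
ultrapower, we also get that the finite subsets of $M$ have unbounded
distortion in every $Z_j$. For this stronger conclusion the hypothesis of
Theorem~\ref{theo:main} is necessary.
\end{rema}

\begin{proof}[Proof of Theorem \ref{theo:spectrum}]
Conditions (ii) and (iii) are necessary because $L_p$ is isometric to a
subspace of $L_q$ when $p=2$ or $q<p<2$, see \cite{AK}. An $n$-point subset of
$L_p$ is isometric to a subset of $\ell_p^{n^2}$ \cite{Ball}, and the identity
$\ell_p^N\to\ell_{p'}^N$ has distortion $N^{|1/p-1/p'|}$. Therefore
$p\mapsto c_{L_p}(A)$ is continuous when $A$ is finite. Separable subspaces of
ultrapowers of $L_p$ are isometric to subspaces of $L_p$ \cite{BL}, so
$c_{L_p}(M)$ is the supremum of $c_{L_p}(A)$ over finite $A\subset M$. It is
thus lower semicontinuous in $p$, which gives (i).

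Conversely, let $S$ satisfy the three conditions. If $2\in S$ a segment will
do, so assume $2\notin S$. Write $S$ as an increasing union of compact sets
$S_m$. For $m\ge1$ and $n\ge3$, cut $[0,1]$ into $\lceil\ln n\rceil$ equal
intervals. For each interval that contains the reciprocal of a point of $S_m$,
select one such point, and call $T_{m,n}\subset S_m$ the selection. Let
$\G_{m,n}$ be given by Lemma~\ref{lemm:or} for the spaces
\[\ell_\infty^m\quad\text{and}\quad \ell_t^n,\ t\in T_{m,n}.\]
Let $M$ be given by Lemma~\ref{lemm:hide} for the union $\G$ of all the
$\G_{m,n}$.

Suppose $p\in S_k$. If $m\ge k$, some $t\in T_{m,n}$ has
$n^{|1/p-1/t|}\le3$, so $c_{\ell_p}(\G_{m,n})\le6$. If $m<k$, the space
$\ell_\infty^m$ gives $c_{\ell_p}(\G_{m,n})\le2k$. Hence $M$ embeds into
$\ell_p$, and so into $L_p$.

Suppose now $q\notin S$. For each $p\in S$ there are $c,\gamma>0$ such that
\begin{equation}
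\lambda_{L_q}(\ell_p^n)\ge c\,n^\gamma\qquad\text{for all }n.
\label{eq:power}
\end{equation}
Indeed $p\neq2$, $p\ne q$, and (iii) excludes $q<p<2$. When $p<\min(q,2)$ or
$p>\max(q,2)$, the estimate follows from the type or the cotype of $L_q$
\cite{AK}. In the remaining case $2<p<q$, it is known to hold with
$\gamma=\frac{(q-p)(p-2)}{p^2(q-2)}$, see \cite{FJS}.

If \eqref{eq:power} holds at $p$, it holds with exponent $\gamma/2$ at every
$t$ such that $|1/t-1/p|<\gamma/2$. By compactness we can thus take $c,\gamma$
uniform on $S_m$, and Lemma~\ref{lemm:or} yields
\[\frac1{c_{L_q}(\G)}\le\frac1{\lambda_{L_q}(\ell_\infty^m)}
   +\frac{\lceil\ln n\rceil}{c\,n^\gamma}.\]
Let $n\to\infty$ and then $m\to\infty$. As $L_q$ has finite cotype, the
right-hand side tends to $0$, so $M$ does not embed into $L_q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemm:or}]
Give $E=E_1\times\dots\times E_m$ the norm $|x|=\max_i|x_i|$, and call $x$
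\emph{balanced} if $|x_i|>|x|/2$ for all $i$. The balanced vectors form an
open cone. Fix a countable dense subgroup $\Gamma$ of $E$. Our frameworks are
the nonempty finite subsets of $\Gamma$, the edges being the pairs whose
difference is balanced.

If $u:E_i\to X$ satisfies \eqref{eq:bilip} with constant $D$, then
$x\mapsto2u(x_i)$ satisfies it on all edges with constant $2D$. This proves
the first inequality.

For the second one we may assume $c_Z(\G)<\infty$. Let $D>c_Z(\G)$, exhaust
$\Gamma$ by increasing finite sets $V_n\ni0$, and choose maps $w_n:V_n\to Z$
that vanish at $0$ and satisfy \eqref{eq:bilip} on edges. Given distinct
$x,y\in\Gamma$ at distance $r$, pick $z\in\Gamma$ with $4r<|z_i|<5r$ for all
$i$. Both $z$ and $x+z-y$ are balanced, so $|w_n(x)-w_n(y)|\le11Dr$ for large
$n$.

The $w_n$ therefore define a Lipschitz map from $\Gamma$ to an ultrapower of
$Z$. Its continuous extension to $E$ satisfies \eqref{eq:bilip} whenever $x-y$
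is balanced. Its derivative $u$ at any point of differentiability then
satisfies
\[|y|\le|u(y)|\le D|y|\qquad\text{for all balanced }y.\]

A unit vector of the factor $E_i$ is the midpoint of two balanced unit
vectors, so $u$ has norm at most $D$ on $E_i$. By definition of $\lambda_Z$,
some unit vector $y_i\in E_i$ has $|u(y_i)|\le D/\lambda_Z(E_i)$. The vector
$y=(y_1,\dots,y_m)$ is balanced and has norm $1$, whence
$1\le|u(y)|\le D\sum_i1/\lambda_Z(E_i)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemm:hide}]
Throughout, $\R^3$ carries the maximum norm and $e_1,e_2,e_3$ is its standard
basis. We rescale each framework so that its nonzero distances are at least
$1$.

\smallskip
\emph{Drawing one framework.} Let $G\in\G$ have underlying space $(V,\rho)$.
Fix a positive integer $L$ at least equal to the sum of all distances in $V$.
Form $V^*=V\cup\{*\}$ by setting $\rho(*,a)=L$ for $a\in V$, and count the
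pairs $\{*,a\}$ as edges of $V^*$.

Orient the edges of $G$ arbitrarily, and number its vertices and its edges,
both starting from $0$. Let $N$ be an even integer at least twice the number
of vertices and twice the number of edges. We define colored \emph{rods} in
$\{0,\dots,N-1\}^3$, a dot marking the coordinate that varies. A vertex $a$
gives the rod
\[(2a,2a,\cdot)\ \text{ of color }a,\]
and the edge number $h$, going from $a$ to $b$, gives the rods
\[(\cdot,2a,2h)\ \text{ of color }a,\qquad
  (2b,\cdot,2h)\ \text{ of color }b.\]
Each of these last two meets the vertex rod of its own color, and they meet
each other at $(2b,2a,2h)$.

Let $s=(s_1,s_2,s_3)$ be a triple of integers $s_i\ge L$. The \emph{cell} of
index $c\in\mathbb{Z}^3$ is $\prod_i[c_is_i,(c_i+1)s_i]$. For $a\in V$, let
$U_a$ be the union of the cells whose index, reduced modulo $N$, lies on a rod
of color $a$. Put $U_*=\R^3$. We claim:
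\begin{itemize}
\item[($\dagger$)] a set of diameter less than $L$ meets at most two of the
sets $U_a$ with $a\in V$, and if it meets two, their colors form an edge.
\end{itemize}
Indeed, the indices of the cells it meets lie in a $2\times2\times2$ block.
This block has exactly one index with even coordinates, say $(2i,2j,2h)$
modulo $N$, and every rod meeting the block goes through that index. Such a
rod has color $j$ if it is parallel to $e_1$, color $i$ if it is parallel to
$e_2$, and color $i=j$ if it is parallel to $e_3$. Two colors can thus occur
only when the edge number $h$ goes from $j$ to $i$.

\smallskip
\emph{The space.} Choose a sequence $(G_k,s^k)_{k\ge1}$ in which every pair
$(G,s)$ as above occurs infinitely often. Denote the associated objects by
$V_k^*,\rho_k,L_k,U^k_a$, and set $\kappa_k=1+c_\R(G_k)$, which is finite.
Choose positive numbers $t_k$ with
\begin{equation}
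12\,\kappa_{k+1}L_{k+1}t_{k+1}\le t_k .
\label{eq:scales}
\end{equation}
Let $M$ be the set of all $(x,\sigma)\in[0,1]^3\times\prod_kV_k^*$ such that
\[x\in t_kU^k_{\sigma_k}\qquad\text{for all }k.\]
The distance between $(x,\sigma)$ and $(x',\sigma')$ is
\[\max\Bigl(|x-x'|,\ \sup_k t_k\rho_k(\sigma_k,\sigma'_k)\Bigr).\]
By \eqref{eq:scales}, when $\sigma\ne\sigma'$ the supremum is attained at the
first $k$ where they differ. This metric induces the product topology and the
sets $U^k_a$ are closed, so $M$ is compact.

Consider a ball of radius $r$ in $M$. The coordinates $\sigma_k$ with $t_k>r$
are constant on it, and those with $t_kL_k\le r/2$ contribute at most $r/2$ to
any distance. By \eqref{eq:scales}, at most one index $k$ is of neither kind.
Cover the projection of the ball to $\R^3$ by $125$ cubes of side $2r/5$. Over
each cube, the remaining coordinate $\sigma_k$ takes at most three values by
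($\dagger$), since $2r/5<t_kL_k$. The ball is thus covered by $375$ sets of
diameter at most $r/2$, and $M$ is doubling.

\smallskip
\emph{The upper bound.} Let $X'\subset X$ be the kernel of a projection of
rank $3$ and norm at most $3$. Then $X$ is isomorphic to $\R^3\oplus_\infty X'$
with a universal constant. Given a finite-dimensional $Y\subset X'$, take
finitely many functionals of norm $1$ that norm $Y$ up to a factor $2$, and a
three-dimensional $H\subset X'$ on which they vanish. Then $H+Y$ is isomorphic
to $\R^3\oplus_\infty Y$ with a universal constant. It follows that
$c_{X'}(\G)$ is at most a universal multiple of $c_X(\G)$. It is therefore
enough to embed $M$ into $\R^3\oplus_\infty X'$ with distortion $8D$, for any
$D>c_{X'}(\G)$.

Put $D_k=\min(D,\kappa_k)$, and choose $w_k:V_k\to X'$ satisfying
\eqref{eq:bilip} on edges with constant $D_k$. After translating each
connected component of the graph, we have $|w_k|\le D_kL_k$. Let $w_k(*)$ be
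any vector of norm $(D_k+1)L_k$. Now $w_k$ satisfies \eqref{eq:bilip} with
constant $3D_k$ on all edges of $V_k^*$, and its image has diameter at most
$3D_kL_k$. Define
\[\varphi(x,\sigma)=\bigl(x,W(\sigma)\bigr),\qquad
  W(\sigma)=\sum_kt_kw_k(\sigma_k).\]
The series converges absolutely, and \eqref{eq:scales} gives
\[\sum_{j>k}3D_jL_jt_j\le t_k/2.\]

Let $(x,\sigma)$ and $(x',\sigma')$ be points of $M$ at distance $d$. If
$\sigma=\sigma'$, their distance is preserved. Otherwise let $k$ be the first
index where the sequences differ, and put
$\delta=t_k\rho_k(\sigma_k,\sigma_k')\ge t_k$, so that
$d=\max(|x-x'|,\delta)$. If $\{\sigma_k,\sigma'_k\}$ is an edge of $V_k^*$,
then
\[\delta/2\le|W(\sigma)-W(\sigma')|\le4D\delta .\]
If it is not, ($\dagger$) forces $|x-x'|\ge t_kL_k$. Then $d=|x-x'|$ and
$|W(\sigma)-W(\sigma')|\le4Dd$. In all cases the images under $\varphi$ are at
a distance between $d/2$ and $4Dd$.

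\smallskip
\emph{The lower bound.} Let $f:M\to Z$ satisfy \eqref{eq:bilip}. Fixing
$G\in\G$, we have to prove $c_Z(G)\le D$.

For a sequence $\sigma$ whose terms are eventually equal to $*$, let
$\Omega_\sigma\subset\R^3$ be the interior of $\{x:(x,\sigma)\in M\}$, and let
$f_\sigma=f(\cdot,\sigma)$ on this set. For a map $F$ and a point where it is
differentiable, write
\[\nu F=(|\partial_1F|,|\partial_2F|,|\partial_3F|).\]
Let $K\subset[1,D]^3$ be the closure of the set of all values taken by all the
$\nu f_\sigma$. It is nonempty and compact, so it has a largest element
$\mu=(\mu_1,\mu_2,\mu_3)$ for the lexicographic order. Uniform convexity
enters through the following statement, proved below.

\begin{lemm}\label{lemm:rigid}
Given $i\in\{1,2,3\}$ and $C,\varepsilon>0$, the following holds for all large
enough $R$. Let $B\subset\R^3$ be a product of three nondegenerate segments,
the first $i$ of which have length at least $R$. Let $F:B\to Z$ be Lipschitz,
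with $\nu F\in K$ almost everywhere. Let $A:\R^3\to Z$ be linear, with
$|Ae_j|\ge\mu_j-1/R$ for all $j$ and $|F-A|\le C$ on $B$. Then the mean of
$|\partial_iF-Ae_i|$ over $B$ is at most $\varepsilon$.
\end{lemm}

Fix $\varepsilon>0$ and put $C=DL+1$. Once $s_i$ is chosen, let $R_i$ be a
threshold for Lemma~\ref{lemm:rigid} in direction $i$ with accuracy
$\varepsilon/(Ns_i)$. We choose successively integers
\[s_3=L,\quad s_2\ge\max(L,R_3),\quad s_1\ge\max(L,R_2,R_3),\]
and then a multiple $\Lambda$ of $Ns_1s_2s_3$ larger than $R_1,R_2,R_3$. Put
$Q=[0,\Lambda]^3$.

Since $\mu\in K$, some $f_\sigma$ has at some $x_0\in\Omega_\sigma$ a
derivative $A$ with $|Ae_j|\ge\mu_j-1/\Lambda$ for all $j$. Take $k$ with
$(G_k,s^k)=(G,s)$, and $x_1\in t_k\Lambda\mathbb{Z}^3$ such that the cube
$x_1+t_kQ$ contains $x_0$. We can take $k$ so large that $\sigma_k=*$, that
this cube lies in $\Omega_\sigma$, and that
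\[|f_\sigma(x_1+t_ky)-f_\sigma(x_1)-t_kAy|\le t_k\qquad(y\in Q).\]

For $a\in V$, let $\sigma^a$ be $\sigma$ with its $k$th term replaced by $a$.
As $U_a$ is invariant under $\Lambda\mathbb{Z}^3$, the formula
\[F_a(y)=\frac{f(x_1+t_ky,\sigma^a)-f_\sigma(x_1)}{t_k}\]
defines a Lipschitz map on $U_a\cap Q$, and $\nu F_a\in K$ almost everywhere.
Put $g_a=F_a-A$. Replacing $\sigma$ by $\sigma^a$ moves a point of $M$ by
$t_kL$, so $|g_a|\le C$. Moreover, \eqref{eq:bilip} gives
\begin{equation}
\rho(a,b)\le|g_a-g_b|\le D\rho(a,b)\quad\text{on }U_a\cap U_b\cap Q.
\label{eq:cross}
\end{equation}

Consider a rod of color $a$ parallel to $e_i$. The cells of $Q$ whose index
lies on it modulo $N$ form a union $T$ of disjoint boxes. Each box has side
$\Lambda$ in direction $i$ and side $s_j$ in the directions $j\neq i$. By our
choices its first $i$ sides are at least $R_i$, so Lemma~\ref{lemm:rigid}
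applies to it. The mean of $|\partial_ig_a|$ over $T$ is therefore at most
$\varepsilon/(Ns_i)$.

Pick $y$ uniformly at random in the union of the cells of $Q$ whose index is
$0$ modulo $N$. For $c\in\{0,\dots,N-1\}^3$, set
\[y_c=y+(c_1s_1,c_2s_2,c_3s_3).\]
The cube $Q$ is tiled by period boxes of sides $Ns_1,Ns_2,Ns_3$, and all the
$y_c$ lie in one of them. As $c$ runs along our rod, they lie on a segment
$I\subset T$ of length $Ns_i$ that crosses this period box. A uniform point of
the random segment $I$ is uniformly distributed in $T$, so
\[\Ex\int_I|\partial_ig_a|\le\varepsilon .\]
The integral bounds the oscillation of $c\mapsto g_a(y_c)$ along the rod. If
$n$ is the number of rods, which depends only on $G$, we can thus fix $y$ so
that the oscillations along all the rods sum to at most $n\varepsilon$.

Define $w(a)=g_a(y_{(2a,2a,0)})$. Let the edge number $h$ go from $a$ to $b$,
and let $c=(2b,2a,2h)$. Following two rods of color $a$ and two rods of color
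$b$, we get
\[|w(a)-g_a(y_c)|+|w(b)-g_b(y_c)|\le n\varepsilon .\]
Together with \eqref{eq:cross} and $\rho(a,b)\ge1$, this yields
\[1-n\varepsilon\le\frac{|w(a)-w(b)|}{\rho(a,b)}\le D+n\varepsilon\]
on every edge. Letting $\varepsilon\to0$, we obtain $c_Z(G)\le D$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemm:rigid}]
We use induction on $i$. Let $\xi_j$ be the value of $\partial_jF$ at a
uniform random point of $B$. Integrating in direction $i$ gives
\begin{equation}
|\Ex\xi_i-Ae_i|\le2C/R .
\label{eq:mean}
\end{equation}

Fix $\theta\in(0,1)$. There is $\eta>0$ such that every $\alpha\in K$ with
$\alpha_j\ge\mu_j-\eta$ for all $j<i$ satisfies $\alpha_i\le\mu_i+\theta$.
Otherwise a limit point of counterexamples would be lexicographically larger
than $\mu$. When $R$ is large, the induction hypothesis and Markov's
inequality show that, with probability at least $1-\theta$, we have
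$|\xi_j|\ge\mu_j-\eta$ for all $j<i$. (For $i=1$ this condition is empty.)
Using also \eqref{eq:mean}, we get for large $R$
\[\mathbb{P}\bigl(|\xi_i|>\mu_i+\theta\bigr)\le\theta,\qquad
  |\Ex\xi_i|\ge\mu_i-\theta .\]

Let $\psi$ be a functional of norm $1$ with $\psi(\Ex\xi_i)=|\Ex\xi_i|$. The
variable $\mu_i+\theta-\psi(\xi_i)$ has mean at most $2\theta$, is at least
$-D$, and is negative with probability at most $\theta$. Its positive part
therefore has mean at most $(2+D)\theta$. By Markov's inequality, outside an
event of probability at most $(3+D)\sqrt\theta$, the vector $\xi_i$ lies in
\[\Sigma=\bigl\{z:\ |z|\le\mu_i+\theta,\
   \psi(z)\ge\mu_i+\theta-\sqrt\theta\bigr\}.\]

The midpoint of two points of $\Sigma$ has norm at least
$(1-\sqrt\theta)(\mu_i+\theta)$, because $\mu_i\ge1$. By uniform convexity,
the diameter of $\Sigma$ is at most a number $\omega(\theta)$ that depends
only on $\theta$, $D$ and $Z$ and tends to $0$ with $\theta$. Comparing
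$\xi_i$ with an independent copy and using \eqref{eq:mean}, we find
\[\Ex|\xi_i-Ae_i|\le\omega(\theta)+4D(3+D)\sqrt\theta+2C/R .\]
This is at most $\varepsilon$ if we first take $\theta$ small and then $R$
large.
\end{proof}

\end{document}
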